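\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Homeo}{\mathrm{Homeo}_+(S^1)}
\newcommand{\PSL}{\mathrm{PSL}_2\R}
\newcommand{\rth}{r^{\mathrm{th}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rems}{Remarks}

\begin{document}

\title[Roots and horizontal foliations]{Roots of orbifold tangent bundles and\\
horizontal foliations on Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

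\begin{abstract}
Let $\Sigma$ be a closed, oriented $2$-orbifold of genus $g\geq 1$. We
determine the connected components of the space of circle actions of its
fundamental group in which some cone point acts non-trivially. These actions
are the holonomies of horizontal $C^0$ foliations on Seifert manifolds with
multiple fibres. For each Euler class that occurs there is one principal
component, and there are $r^{2g}$ further components for each $r$ in an
explicit finite set. The latter come from $r$-spin structures on an auxiliary
orbifold, and in general they contain no geometric action.
\end{abstract}

\maketitle

\section{Introduction}
A foliation of a Seifert manifold is called horizontal if it is transverse
to the fibres. Such a foliation is described by its holonomy, an action of the
fundamental group of the base orbifold on the circle, and the Euler class of
this action records the Seifert invariants. The existence problem for
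horizontal foliations was solved by Eisenbud, Hirsch and Neumann~\cite{ehn81}
in positive genus, and by Jankins and Neumann~\cite{jane85b} and
Naimi~\cite{naim94} in genus zero.

The next question is how many such foliations there are up to deformation,
that is, what the connected components of the space of actions are. For
actions in $\PSL$ the Euler class is the only invariant
\cite{gold88,jane85a}. For smooth actions this fails, as Bowden~\cite{bowd16}
and Vogel~\cite{voge16} showed by means of contact structures. For actions of
surface groups by homeomorphisms, Mann~\cite{mann15} proved that the component
of a geometric action, i.e.\ of a lift of a Fuchsian action to a finite cover
of the circle, is a single semi-conjugacy class. Mann and Wolff~\cite{mawo24}
proved that no other action is rigid. The problem of finding all components,
or just of deciding whether their number is finite, was raised for surface
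groups in \cite{mann15,mawo24}. In the presence of cone points we know of no
upper bound in the literature.

We solve this problem for Seifert manifolds with at least one multiple fibre
over an oriented base of genus $g\geq 1$. Write the Euler class as a tuple of
rational numbers $\theta_1,\ldots,\theta_n$, with the circle oriented such
that $\sum\theta_j\leq 0$. If there is any action with this Euler class, the
number of components turns out to be
\[ 1+\sum_r r^{2g}. \]
The sum extends over the integers $r\geq 2$ for which
$\sum_j\lceil r\theta_j\rceil=2-2g$ and none of the intervals
$[(\lceil r\theta_j\rceil-1)/r,\theta_j)$ contains a fraction of denominator
less than~$r$. At most one of these $r$ belongs to geometric actions. The Euler
class and the geometric actions are therefore far from accounting for all
components. For instance, the torus with one cone point of order $\alpha$ has
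$1^2+2^2+\cdots+(\alpha-1)^2$ components with $\theta_1=-1/\alpha$.

Our point of departure is the work of Geiges and Gonzalo~\cite{gego12} on
$\rth$ roots of the unit tangent bundle of an orbifold. They describe these
roots through the Raymond--Vasquez relations, and they bring them into standard
form by Dehn twists that perform Euclid's algorithm in each handle. We apply
this scheme to arbitrary circle actions. The reduction to standard form gets
stuck exactly when the Raymond--Vasquez relations hold for an auxiliary
orbifold, whose cone orders depend on~$r$.

Several other ideas are borrowed. Euclid's algorithm for pairs of circle
homeomorphisms occurs in \cite{mann15,mawo24}. The step maps of
Section~\ref{section:frames} come from \cite{jane85b} and from Calegari and
Walker~\cite{cawa11}. The ordering argument in Section~\ref{section:separate}
is adapted from~\cite{mann15}. What we call the level plays the part of the
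twisting number in the work of Giroux~\cite{giro01} and Massot~\cite{mass08} on
contact structures, where similar arithmetic conditions appear.

Sections \ref{section:actions} and~\ref{section:roots} fix notation and
construct actions from roots. In Sections \ref{section:twists}
and~\ref{section:standard} we bring the handles into standard form one at a
time (Propositions \ref{prop:dense} and~\ref{prop:standard}). Their interaction
with the cone points is the subject of Section~\ref{section:frames}, which
yields an upper bound on the number of components. The matching lower bound is
prepared in Section~\ref{section:separate}. The classification
(Theorem~\ref{thm:main}) follows in Section~\ref{section:components}, together
with a comment on genus zero, which we do not settle. Apart from basic facts
about circle homeomorphisms, for which see \cite{ghys01,kaha95}, the proof is
self-contained.

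\section{Circle actions of orbifold groups}
\label{section:actions}
Let $\Sigma$ be a closed, oriented orbifold of genus $g\geq 1$ with cone points
of orders $\alpha_1,\ldots,\alpha_n$. With $[a,b]=aba^{-1}b^{-1}$, its
fundamental group is
\[ \pi^{\orb}=\Bigl\langle a_1,b_1,\ldots,a_g,b_g,q_1,\ldots,q_n\Bigm|
\prod_i[a_i,b_i]\prod_jq_j=1,\ q_j^{\alpha_j}=1\Bigr\rangle. \]

Write $T^s$ for the translation of $\R$ by~$s$, and $G$ for the group of
increasing homeomorphisms of $\R$ commuting with $T=T^1$, with the uniform
topology. As a set of functions, $G$ is convex and closed under $\max$ and
$\min$. Inequalities between maps are meant to hold at every point. The
translation number $\tau\colon G\to\R$ is continuous and monotone, and it
vanishes exactly on the maps with a fixed point. If $c<c'$ and
$\tau(c)=\tau(c')$, then this number is rational \cite[Section~11.1]{kaha95}.
Points, intervals and sign changes are always counted modulo~$1$, and local
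modifications are repeated periodically.

Given an action $\pi^{\orb}\to\Homeo$, we lift the generators to $G$, keeping
their names, in such a way that
\begin{equation}
\label{eqn:relation}
f_1\cdots f_g\,q_1\cdots q_n=\id,\qquad\text{where } f_i=[a_i,b_i].
\end{equation}
The numbers $\theta_j=\tau(q_j)\in\frac{1}{\alpha_j}\Z$ are well defined up to
adding integers with sum zero. We call $\theta=(\theta_1,\ldots,\theta_n)$ the
\emph{Euler class}, and we set $e=\sum\theta_j$. The actions with Euler class
$\theta$ form an open and closed subset $\calR(\theta)$ of
$\mathrm{Hom}(\pi^{\orb},\Homeo)$. Reflection of the circle identifies
$\calR(\theta)$ with $\calR(-\theta)$. If $\alpha_j$ is the exact denominator
of~$\theta_j$, then $\calR(\theta)$ is the space of holonomies of horizontal
foliations on the Seifert manifold with unnormalised invariants~$\theta$.
\emph{We assume throughout that not all $\theta_j$ are integers.}

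The map $\psi_j=\frac{1}{\alpha_j}\sum_{m=0}^{\alpha_j-1}q_j^m\in G$ satisfies
$q_j=\psi_j^{-1}T^{\theta_j}\psi_j$. From now on, $q_j$ always denotes a
conjugate of~$T^{\theta_j}$, and we use such linearising maps $\psi_j$ as convex
coordinates for it. For example, if $\tau(c)<\theta_j$, the set of $\psi\in G$
with $\psi\circ c<\psi+\theta_j$ is convex, and it contains the average of
sufficiently many iterates of~$c$. Hence
\begin{equation}
\label{eqn:majorant}
\{q_j: q_j>c\}\ \text{ is non-empty and path-connected if }\ \tau(c)<\theta_j.
\end{equation}

The \emph{pattern} of $c\in G$ is the function $\mathrm{sign}(c-\id)$, and the
\emph{gaps} of $c$ are the components of $\R\setminus\Fix c$. We call $c$
\emph{simple} if $\Fix c$ is finite and non-empty, and $c-\id$ changes sign at
each fixed point. We call $c$ \emph{tame} if either it has no fixed points, or
it has finitely many and $c-\id$ takes both signs.

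\begin{lem}
\label{lem:pattern}
Suppose that $c,c'\in G$ have fixed points, and that $s\in G$ carries the
pattern of $c$ to that of~$c'$.
\begin{itemize}
\item[(a)] There is a $\psi\in G$ with $\psi c\psi^{-1}=c'$ and $\psi=s$ on
$\Fix c$. If\/ $\Fix c$ is finite, these $\psi$ form a path-connected set.
\item[(b)] If $c,c',s$ vary along paths, with $\Fix c$ finite and moving by an
isotopy, then $\psi$ can be chosen to vary continuously.
\item[(c)] Let $(c_\nu,c_\nu',s_\nu)$ be a sequence of such triples converging
to $(c,c,\id)$, with $\Fix c_\nu\to\Fix c$ in the Hausdorff sense. Then one
can choose $\psi_\nu\to\id$.
\end{itemize}
\end{lem}

\begin{proof}
Pick a point $y$ in each gap of~$c$. Let $\psi$ map the interval between $y$
and $cy$ affinely to that between $sy$ and $c'sy$, and extend it equivariantly
over the gap. On a gap, any two conjugacies differ by an element of the
centraliser of~$c$, which is a copy of the convex set~$G$. This proves~(a).

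Elements of $G$ converge uniformly to $\psi\in G$ as soon as each point of the
graph of $\psi$ is a limit of points of their graphs. This gives (b) if we move
the points $y$ with the isotopy. In~(c), every gap of $c$ is a limit of gaps
of~$c_\nu$. We enumerate the points $y$ chosen for~$c$, and in each gap of
$c_\nu$ we use the first of them that it contains, if there is one. The same
criterion then applies.
\end{proof}

In particular, a map with fixed points is conjugate to the time-one map of a
Lipschitz vector field, so it lies on a one-parameter subgroup of~$G$.

\section{Roots and exceptional degrees}
\label{section:roots}
Let $\Sigma'$ be an orbifold of genus $g$ with cone orders
$\alpha_1',\ldots,\alpha_n'$, where order $1$ is allowed. An $\rth$ root of its
unit tangent bundle $ST\Sigma'$, or $r$-spin structure, is an $r$-fold
fibrewise connected covering. The Seifert invariants
$\theta_j'=\beta_j/\alpha_j'$ of a root are characterised by the
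Raymond--Vasquez relations \cite[Section~4]{gego12}. With unnormalised
invariants and our choice of sign, these say that there are integers $p_j$ with
\begin{equation}
\label{eqn:rava}
r\beta_j=1+p_j\alpha_j',\qquad \sum_j(p_j+1)=2-2g.
\end{equation}
They imply $r\sum\theta_j'=\chi^{\orb}(\Sigma')$.

\begin{defn}
An integer $r\geq 2$ is \emph{exceptional} for $\theta$ if \eqref{eqn:rava} has
a solution with $1\leq\alpha_j'<r$ and
\[ \frac{p_j}{r}<\theta_j\leq\frac{\beta_j}{\alpha_j'},\qquad j=1,\ldots,n. \]
\end{defn}

Here $p_j=\lceil r\theta_j\rceil-1$, and $\beta_j/\alpha_j'$ is the successor of
$p_j/r$ in the Farey sequence of order~$r$. So $\Sigma'$ is determined by
$\theta$ and~$r$, and the definition agrees with the condition in the
introduction. We have $re\leq\chi^{\orb}(\Sigma')\leq 0$. Equality in both
places would make all $\theta_j$ integers, hence $e<0$. From $2-2g<re+n$ we get
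$r<(2g-2+n)/|e|$, so only finitely many $r$ are exceptional.

For $c\in G$ put $c^{(r)}(x)=c(rx)/r$. An action in $\calR(r\theta)$ has
$r^{2g}$ \emph{$r$-fold lifts} in $\calR(\theta)$, given by
\[ T^{s_i/r}a_i^{(r)},\quad T^{t_i/r}b_i^{(r)},\quad q_j^{(r)},\qquad
(s_1,t_1,\ldots,s_g,t_g)\in\Z_r^{2g}. \]
For $\theta=\theta'$ and a Fuchsian action, these are the holonomies of the
weak stable foliations on the $r^{2g}$ roots of~$ST\Sigma'$.

\section{Dehn twists and Euclid's algorithm}
\label{section:twists}
For a pair $(a,b)\in G^2$ we always write $f=[a,b]$ and $b'=aba^{-1}=fb$. The
pair is \emph{regular} if $b-\id$ takes both signs and
$\Fix b\cap\Fix b'=\emptyset$. This is an open condition.

The Dehn twists in a handle act by
\[ (a,b)\longmapsto(ab^{\pm1},b),\qquad (a,b)\longmapsto(a,ba^{\pm1}). \]
A \emph{twisting} is a composition of these moves and of multiplications of $a$
or $b$ by powers of~$T$. Twistings preserve~$f$, and the twistings of the $g$
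handles act on $\calR(\theta)$ by homeomorphisms.

\begin{lem}
\label{lem:euclid}
The pairs that become regular after a twisting form an open and dense subset
of~$G^2$. It contains all pairs for which $f$ has no fixed point.
\end{lem}

\begin{proof}
Arrange that $a,b>\id$. If $a>b$, replace $a$ by $ab^{-1}$. If $b>a$, replace
$b$ by $ba^{-1}$. The replaced map decreases but remains greater than~$\id$,
and we repeat. If neither inequality holds, then $ba^{-1}$ has a fixed point;
we replace $b$ by this map and stop.

Suppose the algorithm never stops. Since $\tau(a),\tau(b)>0$, both kinds of
step occur infinitely often. If a step $a\mapsto\hat a$ is followed by one of
the other kind, then $a=\hat ab>\hat a^2$, so $\tau(\hat a)\leq\tau(a)/2$. The
same goes for~$b$. Thus $\tau(a)$ and $\tau(b)$ tend to zero. At each stage
$f^{-1}a=bab^{-1}>\id$ and $fb>\id$, i.e.\ $b^{-1}<f<a$. So $f$ has a fixed
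point.

If $f$ has no fixed point, the algorithm therefore stops. The resulting pair is
regular, since $b'>b$ or $b'<b$, and both maps have fixed points.

An arbitrary pair can be approximated by one for which $a$ and $b^{-1}$ map a
small closed neighbourhood of $\frac1N\Z$ into itself, for some large~$N$. The
algorithm preserves this property, which together with $a>\id$ forces
$\tau(a)\geq 1/N$. So it stops. Once $b$ has a fixed point, we perturb $b$ to be
simple, and then $a$ to make the pair regular.
\end{proof}

\begin{lem}
\label{lem:absorb}
Let $(a,b)$ be regular and $f_\nu\to f$. Then for large $\nu$ there are pairs
$(a_\nu,b_\nu)\to(a,b)$ with $[a_\nu,b_\nu]=f_\nu$ and $b_\nu$ simple.
\end{lem}

\begin{proof}
Choose simple maps $c_\nu\to b$ with $\Fix c_\nu\to\Fix b$. Let $V,V'$ be
disjoint closed neighbourhoods of $\Fix b$ and $\Fix b'$. Take a smooth
periodic function $\lambda\geq 0$ with $|\lambda'|<1$ that vanishes on $V$ and
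is positive on~$V'$. Define $b_\nu\in G$ as the pointwise median of
\[ c_\nu\circ(\id-\lambda),\qquad f_\nu^{-1}ac_\nu a^{-1},\qquad
c_\nu\circ(\id+\lambda). \]
Then $b_\nu\to b$. For large $\nu$ we have $b_\nu=c_\nu$ on $V$ and
$f_\nu b_\nu=ac_\nu a^{-1}$ on~$V'$, so that $b_\nu$ and $a^{-1}f_\nu b_\nu a$
both have the pattern of~$c_\nu$. By Lemma~\ref{lem:pattern}(c) the first is
conjugated to the second by some $\psi_\nu\to\id$. Put $a_\nu=a\psi_\nu$.
\end{proof}

In the next lemma the generators are not required to
satisfy~\eqref{eqn:relation}.

\begin{lem}
\label{lem:insert}
Let $w$ be one of the words $[a_1,b_1]$ and
$[a_2,b_2]\cdots[a_g,b_g]q_1\cdots q_n$. If $w$ fixes the points of a finite
set $X\neq\emptyset$, then an arbitrarily small perturbation of the generators
makes $w-\id$ change sign as often as we like, arbitrarily close to each point
of~$X$.
\end{lem}

\begin{proof}
The generators in $w$ define a circle action of a free product $\Lambda$ of
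cyclic groups, in which we give $q_j$ the order of $\theta_j$ in $\Q/\Z$. The
element $w\in\Lambda$ is non-trivial, as some $\theta_j$ is not an integer.
Non-trivial elements of finite order act without fixed points, so the
stabiliser $\Lambda_x$ of $x\in X$ is free. Place copies of a faithful action
of $\Lambda_x$ on an interval, and of its mirror image, side by side. This
gives an action on an interval in which $w-\id$ changes sign many times.

Now apply Denjoy's construction: replace the points of the orbit $\Lambda x$ by
intervals, on whose union $\Lambda$ acts by the induced action. The new action
tends to the old one as the total inserted length tends to zero. The other
fixed points of $w$ survive, so we can treat the points of $X$ in turn.
\end{proof}

We shall often regard $f_1,\ldots,f_g,q_1,\ldots,q_n$ as the unknowns
in~\eqref{eqn:relation}. Put
\[ F_0=\id,\qquad F_i=f_1\cdots f_i,\qquad F_g=(q_1\cdots q_n)^{-1}. \]
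The solutions are then parametrised by arbitrary elements
$F_1,\ldots,F_{g-1},\psi_1,\ldots,\psi_n$ of~$G$, and the pattern of $f_i$ is
the sign of $F_i-F_{i-1}$.

\begin{lem}
\label{lem:tame}
Any solution of \eqref{eqn:relation} can be moved along an arbitrarily short
path so that all $f_i$ become tame. If a specified $f_i$ has a fixed point, we
can arrange that it still has one at the end.
\end{lem}

\begin{proof}
By convexity it suffices to find a nearby solution. If the specified map has a
fixed point, first make $f_i-\id$ take both signs. For $g\geq 2$ this is done by
moving $F_i$ or~$F_{i-1}$. For $g=1$ we use Lemma~\ref{lem:insert}, whenever
$f_1$ has a fixed point. Then approximate all parameters by real analytic
diffeomorphisms. This settles the case $g=1$. For $g\geq 2$, add generic small
constants to $F_1,\ldots,F_{g-1}$, so that all zeros of the $F_i-F_{i-1}$ become
transverse.
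\end{proof}

Call an action \emph{prepared} if all $b_i$ have simple lifts and all $f_i$ are
tame.

\begin{prop}
\label{prop:dense}
The images of prepared actions under twistings are dense in $\calR(\theta)$.
\end{prop}

\begin{proof}
We first approximate a given action by one in which $(a_1,b_1)$ becomes regular
after a twisting. By Lemma~\ref{lem:euclid} we may suppose that $f_1$ has a
fixed point.

Call $c\in G$ \emph{wild} if $c-\id$ changes sign infinitely often near each of
its fixed points. Let $w$ be as in Lemma~\ref{lem:insert}, $I$ a closed
interval with rational ends, and $N\geq 1$. By that lemma, it is an open and
dense condition on the generators that either $w$ has no fixed point in~$I$, or
$w-\id$ changes sign $N$ times within distance $1/N$ of~$I$. By Baire's
theorem, $w$ is generically wild.

Now perturb $(a_1,b_1)$ and the remaining generators independently. Using
Lemmas \ref{lem:euclid} and~\ref{lem:insert}, we obtain a sequence of
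perturbations in which the first pair becomes regular after a twisting, and in
which
\[ c_\nu=[a_1,b_1],\qquad c_\nu'=(f_2\cdots f_g\,q_1\cdots q_n)^{-1} \]
are wild, converge to the original~$f_1$, and have fixed point sets converging
to $\Fix f_1$.

Fix $\varepsilon>0$. Each of the finitely many gaps of $f_1$ of length at least
$\varepsilon$ is a limit of gaps of $c_\nu$, and of gaps of~$c_\nu'$, of the
same sign. For large~$\nu$, what remains can be cut, at fixed points which are
accumulated by fixed points from both sides, into intervals of length less than
$3\varepsilon$. We do this so that corresponding cut points for $c_\nu$ and
$c_\nu'$ are $\varepsilon$-close. In each of these intervals the fixed points
form a Cantor set containing the ends, and between any two gaps there are gaps
of both signs. By the back-and-forth argument, any two such patterns are
homeomorphic. So there are maps $s_\nu\to\id$ carrying the pattern of $c_\nu$
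to that of~$c_\nu'$. Conjugating the first pair by the maps $\psi_\nu\to\id$ of
Lemma~\ref{lem:pattern}(c) restores~\eqref{eqn:relation}.

We may thus assume that the first pair is regular. After perturbation and
twisting, the other pairs are regular too, and Lemma~\ref{lem:absorb} lets the
first pair absorb the resulting change of~$f_1$. Finally, apply
Lemma~\ref{lem:tame}, and then Lemma~\ref{lem:absorb} to every pair.
\end{proof}

\section{Standard forms for a handle}
\label{section:standard}
\begin{defn}
A \emph{marking} of $f\in G$ of \emph{level} $k\geq 1$ is a set
$X=\{x_l\}_{l\in\Z}$ with $x_l<x_{l+1}$, $x_{l+k}=x_l+1$ and
\[ x_{l-1}<f(x_l)<x_{l+1}. \]
\end{defn}

A marking allows us to write $f$ as a commutator. Let $y_l$ be the midpoint
between the two numbers
\[ \max(x_l,f^{-1}x_l)<\min(x_{l+1},f^{-1}x_{l+1}). \]
For small $\varepsilon>0$ define $b\in G$ by
$b(x_l-\varepsilon)=y_{l-1}+\varepsilon$ and
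$b(x_l+\varepsilon)=y_l-\varepsilon$, together with the requirement that
\begin{align*}
b-\id-f^{-1} &\ \text{ be affine on } [x_l-\varepsilon,x_l+\varepsilon],\\
b^{-1}-\id-f &\ \text{ be affine on } [y_l-\varepsilon,y_l+\varepsilon].
\end{align*}
If $\varepsilon$ is small enough, these affine functions are increasing. Then
$b-\id$ and $b-f^{-1}$ increase strictly, from negative to positive values, on
the first interval. So do $b^{-1}-\id$ and $b^{-1}-f$ on the second. Hence $b$
and $fb$ are both simple with $2k$ fixed points. For any $a\in G$ conjugating
$b$ to~$fb$, we call $(a,b)$ a \emph{standard pair} over $(f,X)$.

By Lemma~\ref{lem:pattern}, any path of marked maps $(f,X)$ lifts to a path of
standard pairs with given initial point. Up to replacing $a$ by $T^ma$, the
standard pairs over a fixed $(f,X)$ form at most $k$ path components.

Now let $(a,b)$ be any pair with $b$ simple. A gap of $b$ or $b'$ is called
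\emph{removable} if its closure contains no fixed point of the other of these
two maps, and none of~$f$.

\begin{lem}
\label{lem:cancel}
Suppose that $b$ has at least four fixed points, and that $J$ is a gap of $b$
such that $J$ and $aJ$ are removable. Then there is a path of pairs with
constant commutator whose final effect on the patterns of $b$ and $b'$ is to
merge $J$ and~$aJ$, respectively, with the two adjacent gaps.
\end{lem}

\begin{proof}
The closures of $J$ and $aJ$ are disjoint modulo~$1$, for otherwise one would
contain an end of the other. On $\overline J$ the functions $b-f^{-1}$ and
$\id-f^{-1}$ have no zeros, and they agree at the ends. So over $\overline J$
the graph of $f^{-1}$ misses the closed region between the graphs of $b$
and~$\id$. Likewise, over $a\overline J$ the graph of $f$ misses the region
between $b'$ and~$\id$.

Let $U$ be a small open neighbourhood of~$\overline J$. Choose a path
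$c_t\in G$ with $c_0=b$ and $c_t=b$ outside~$U$, such that $c_1$ has no fixed
point in~$U$, and such that the graphs over $U$ stay close to the first region.
Then $fc_t$ has no fixed point in~$\overline U$, and $f^{-1}ac_ta^{-1}$ has none
in~$a\overline U$. Define $b_t$ to be $c_t$ on~$U$, to be $f^{-1}ac_ta^{-1}$
on~$aU$, and to be $b$ elsewhere.

The maps $b_t$ and $c_t$ differ only on~$aU$, which is relatively compact in a
gap of~$b$. Since $b$ has at least four gaps, one end $p$ of this gap is not an
end of~$J$. Neither map has a fixed point in $a\overline U$ or between $aU$
and~$p$. Take the identity on the side of $aU$ facing away from~$p$, and
continue it equivariantly towards~$p$. Extended by the identity, this gives a
path $\psi_t$ from $\id$ with $\psi_tc_t\psi_t^{-1}=b_t$.

In the same way, $a^{-1}fb_ta$ differs from $c_t$ only on $a^{-1}U$, and we find
$\psi_t'$ with $\psi_t'c_t(\psi_t')^{-1}=a^{-1}fb_ta$. The required path is
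$(a\psi_t'\psi_t^{-1},b_t)$.
\end{proof}

\begin{prop}
\label{prop:standard}
Let $b$ be simple with $2k$ fixed points, and let $f$ be tame. Then $(a,b)$ is
joined, by a path with constant commutator, to a standard pair of level at
most~$k$. If $f$ has a fixed point, the level can be taken to be~$1$.
\end{prop}

\begin{proof}
When $b$ and $b'$ have no common fixed point, their fixed points divide the
circle into $4k$ intervals. These are alternately \emph{pure}, where the two
patterns agree, and \emph{mixed}, where they differ. A mixed interval is a
\emph{cap} if both its ends are fixed by the same map, and a \emph{passage}
otherwise. The two pure neighbours of a cap have the same sign; those of a
passage have opposite signs.

The closure of a mixed interval contains no fixed point of~$f$, so caps are
removable gaps. An end of a pure interval is fixed by $b$ if the sign of
$f-\id$ at that end is the sign of the interval, and by $b'$ otherwise. So a
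pure interval without fixed points of $f$ is a removable gap as well. Notice
that $b$ and $b'$ each have $k$ gaps of either sign, matched by~$a$. Therefore:
\begin{itemize}
\item[$(*)$] If $k\geq 2$ and there are more than $k$ removable gaps of the same
sign, then Lemma~\ref{lem:cancel} lowers~$k$.
\end{itemize}

\emph{Case 1: $f$ has no fixed point,} say $f>\id$. All $2k$ pure intervals are
removable. By~$(*)$ we can lower $k$ until there is no cap or $k=1$. In the
latter case there is no cap either, since $b'>b$ forces pure intervals of both
signs. So the positive gaps $(u_l,v_l)$ of $b$ and $(u_l',v_l')$ of $b'$ are
nested. As $f(v_l)=b'(v_l)$, we have
\begin{equation}
\label{eqn:nested}
u_l'<u_l<v_l,\qquad f(v_l)<v_l'<u_{l+1}'.
\end{equation}
In particular, $X=\{u_l\}$ is a marking.

For given points satisfying~\eqref{eqn:nested}, the maps $b$ with these two
patterns form a convex set. It has an element depending continuously on the
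points, defined as follows, where $\lambda$ increases affinely from $0$ to~$1$.
Take $b=(1-\lambda)f^{-1}+\lambda\,\id$ on $[u_l',u_l]$, and
$b^{-1}=(1-\lambda)\,\id+\lambda f$ on $[v_l,f^{-1}v_l']$. Let $b$ on
$[u_l,v_l]$ and $fb$ on $[v_l',u_{l+1}']$ be rescaled copies of $\sqrt x$
and~$x^2$, respectively.

The solutions of \eqref{eqn:nested} with given $u_l$ form a path-connected set,
as one sees by moving $u_l'$ and $v_l$ towards~$u_l$, and the conditions are
open. A standard pair over $(f,X)$ is of the same nested form, with its points
$u_l$ as close to $X$ as we please. So we can join $b$ to the standard map
through nested ones, and $a$ follows by Lemma~\ref{lem:pattern}.

\emph{Case 2: $f$ has fixed points.} By Lemma~\ref{lem:pattern} it suffices to
find a path along which the commutator has constant pattern, since we can
conjugate it back to~$f$. Write
\[ b'=C_0^{-1}C_1,\qquad b=C_2^{-1}C_1,\qquad f=C_0^{-1}C_2 \]
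with $C_m\in G$. The patterns $\sigma_1,\sigma_2,\sigma_3$ of
$b',b^{-1},f^{-1}$ are the signs of $C_1-C_0$, $C_2-C_1$ and $C_0-C_2$. So the
triples $(C_m)$ with given patterns form a convex set. At each point, the three
signs either all vanish or include both $+$ and~$-$.

Conversely, suppose that three patterns satisfy this condition. Let $\chi_m$ be
$\sigma_m$ times the distance from the zeros of~$\sigma_m$, with positive and
negative parts $\chi_m^\pm\geq 0$. The Lipschitz functions
\[ D_m=\chi_m^+\sum_l\chi_l^- -\chi_m^-\sum_l\chi_l^+ \]
have signs $\sigma_m$ and sum zero. For small $\eta>0$ the patterns are realised
by $C_0=\id$, $C_1=\id+\eta D_1$ and $C_2=\id-\eta D_3$. Consequently, any
isotopies of the patterns of $b$ and $b'$ respecting the sign condition are
realised by a path of pairs, and we may prescribe the final $b$ and~$b'$. We
shall use two such moves.
\begin{itemize}
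\item[(A)] A passage can be shrunk and slid through the adjacent pure
intervals. It degenerates to a point whenever it crosses a fixed point of~$f$.
\item[(B)] Suppose a pure interval contains a single fixed point $p$ of~$f$, at
which $f-\id$ changes sign. Its ends are then fixed by different maps, and they
can be moved through each other at~$p$. Each of the two adjacent mixed
intervals changes from a passage to a cap, or vice versa.
\end{itemize}
A common fixed point of $b$ and $b'$ is the middle stage of one of these moves,
so we may assume that there is none. Fix a point $p$ where $f-\id$ changes
sign.

Let $k\geq 2$. If there is no cap, slide two consecutive passages to either
side of $p$ and apply~(B). If there is no passage, we have $2k$ caps of the same
sign, and $(*)$ applies. Suppose there are both caps and passages. Slide the
passages to the left, one after the other, until the pure interval to the left
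of each is removable. Together with the caps, this gives $2k$ removable gaps.
Now take a passage that is followed by a cap, and slide it to the right, up to
that cap. In our list of $2k$ removable gaps, this replaces one gap by a gap of
the opposite sign. So $(*)$ applies either before or after this last move.

We may therefore assume $k=1$, in which case the patterns determine the pair up
to deformation and $a\mapsto T^ma$. There are either two passages or two caps.
Suppose there are two caps. Insert into the pure interval containing $p$ two
further small caps, one on either side of~$p$; one belongs to $b$ and the other
to~$b'$. Realise these patterns by a pair in which $a$ matches the two old caps,
and hence also the two new ones. Cancelling the new caps by
Lemma~\ref{lem:cancel} gives back the original patterns. Cancelling the old
caps and applying (B) gives two passages.

Finally, by (A) two passages can be moved to the position they have in a
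standard pair over $(f,p+\Z)$.
\end{proof}

\section{Lowering the level}
\label{section:frames}
A \emph{frame} is a solution $(f_i,q_j)$ of \eqref{eqn:relation} together with a
marking $X_i$ of each~$f_i$, of some level~$k_i$. An action is \emph{standard}
over a frame if all its pairs $(a_i,b_i)$ are. As we have seen, paths of frames
lift to paths of standard actions.

\begin{lem}
\label{lem:one}
Frames exist if and only if
\begin{equation}
\label{eqn:ehn}
\sum\lfloor\theta_j\rfloor\leq 2g-2\qquad\text{and}\qquad
\sum\lceil\theta_j\rceil\geq 2-2g.
\end{equation}
The frames with all $k_i=1$ form a path-connected space.
\end{lem}

\begin{proof}
Any marking contains one of level~$1$, so let $X_i=x_i+\Z$. After a small
perturbation we may choose $0<x_{i+1}-x_i<1$. Put $u_i=F_{i-1}(x_i)$,
$v_i=F_i(x_i)$, $z_0=x_g$ and $z_j=q_j^{-1}(z_{j-1})$. Then
\[ u_1=x_1,\qquad |v_i-u_i|<1,\qquad 0<u_{i+1}-v_i<1,\qquad v_g=z_n. \]
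Moreover, $z_{j-1}-z_j$ lies strictly between $\lfloor\theta_j\rfloor$ and
$\lceil\theta_j\rceil$, or equals $\theta_j$ if this is an integer.

These conditions define a convex set of tuples $(x,u,v,z)$. Over each tuple the
possible $F_i$ and $\psi_j$ form a convex set, and piecewise linear
interpolation provides a continuous section. This proves connectedness. The
conditions on $x,u,v$ can be met precisely when $|z_0-z_n|<2g-1$, which is
possible precisely under~\eqref{eqn:ehn}.
\end{proof}

Condition \eqref{eqn:ehn} is the existence criterion of~\cite{ehn81}. When it
holds, all standard actions of level $1$ lie in one connected component
$\calP(\theta)$ of $\calR(\theta)$, the \emph{principal component}.

This component is invariant under twistings. Indeed, in a standard pair there
is a point where both $b>\id$ and $b'>\id$, and we may choose $a$ to fix it.
Then $a$ and $b$ lie on one-parameter subgroups, and the paths $(ab^t,b)$ and
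$(a,ba^t)$ realise the two Dehn twists.

\begin{prop}
\label{prop:stuck}
Let $\calC$ be a path component of the space of frames in which some level is
greater than~$1$. Suppose that no $f_i$ with $k_i>1$ has a fixed point anywhere
on~$\calC$. Then all levels equal a number $r$ that is exceptional for $\theta$
or for~$-\theta$, and $\calC$ is determined by~$r$.
\end{prop}

\begin{proof}
After a reflection we may assume that $f_i>\id$ on $\calC$ for some $i$ with
$k_i>1$.

\emph{Step 1. Everywhere on $\calC$ we have}
\begin{equation}
\label{eqn:positive}
f_m(x)>x\quad\text{for all $m$ and all $x\in X_m$.}
\end{equation}
Suppose $f_m(x)\leq x$. By adding $\pm s$ to the partial products between the
indices $i$ and~$m$, we replace $f_i$ by $F_{i-1}^{-1}T^{-s}F_i$ and $f_m$ by
$F_{m-1}^{-1}T^sF_m$, leaving the other maps unchanged. Let $s$ increase
from~$0$. The map $f_i$ acquires a fixed point at some $s<1$, and until then its
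marking remains valid. If $k_m=1$, the marking of $f_m$ is valid for all $s<1$.
If $k_m>1$, then $f_m<\id$ initially, and its marking is valid until it
acquires a fixed point. Either way we contradict the hypothesis.

It follows that $\calC$ remains a path component if we drop the lower
inequalities $x_{l-1}<f(x_l)$ from the definition of a marking. We do so for
the rest of the proof.

\emph{Step 2. Diagrams.} By a monotone map we mean a non-decreasing,
left-continuous map $\R\to\R$ commuting with~$T$. It has a translation number,
and it is the pointwise limit of a strictly increasing sequence in~$G$. For a
set $Y=\{y_l\}$ with $y_{l+k}=y_l+1$, and $p\in\Z$, the \emph{step map}
$S(Y,p)$ sends $(y_{l-1},y_l]$ to~$y_{l+p}$. It has $k$ steps and translation
number~$p/k$. A monotone map with periodic orbit $Y$ is bounded above by the
step map on $Y$ with the same translation number.

Put $N=g+n$. A \emph{diagram} is a tuple of monotone maps $s_1,\ldots,s_N$ such
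that
\[ s_i=S(X_i,1)\ \text{ for } i\leq g,\qquad \tau(s_{g+j})<\theta_j,\qquad
\tau(s_1\cdots s_N)>0, \]
where $X_i$ is any periodic set of $k_i$ points. A diagram gives rise to frames
as follows. By left-continuity and compactness there are $c_m\in G$ with
$c_m<s_m$ and $c_1\cdots c_N>\id$. Choose $q_j>c_{g+j}$
by~\eqref{eqn:majorant}, put $f_i=c_i$ for $i\geq 2$, and solve
\eqref{eqn:relation} for~$f_1$. Then $f_1<c_1$, so the $X_i$ are markings.

Any two choices of $(c_m)$ can be increased linearly to their maximum. With
\eqref{eqn:majorant} this shows that the path component of the frame depends
only on the diagram. The same $c_m$ can be used after increasing some
$s_{g+j}$ (keeping $\tau<\theta_j$), or after moving the points of a step map
slightly. So these operations do not change the path component. Every frame
comes from a diagram: increase $f_1$ slightly, and decrease the $q_j$ by even
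less.

Increasing the maps $s_{g+j}\in G$ just obtained, we first make their
translation numbers rational and then turn them into step maps. Among the
diagrams for $\calC$ that consist of step maps, call those with the least total
number of steps \emph{minimal}.

\emph{Step 3. Minimal diagrams.} Follow a periodic orbit of $s_1\cdots s_N$
through the factors. Suppose it misses a step of some~$s_m$. Lower the value on
that step to the value on the preceding one. The orbit persists, so the
translation number of the product is still positive. If $m\leq g$, choosing
$c_m$ below the lowered map gives a frame in $\calC$ that
violates~\eqref{eqn:positive}. If $m>g$, the lowered map has a periodic orbit
with fewer points than $s_m$ has steps, and passing to the corresponding step
map contradicts minimality.

So the orbit meets every step. Hence all factors have the same number
$r\geq 2$ of steps, and each step contains exactly one value of the factor
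applied before. Write $Y_0,\ldots,Y_{N-1},Y_N=Y_0$ for the defining sets, in
the order in which the factors are applied. After a small perturbation we can
number their points such that
\[ y_{m,l}<y_{m+1,l}<y_{m,l+1},\qquad y_{N,l}=y_{0,l+w}, \]
for some integer $0<w<N$. Let $p_j$ be the shift of~$s_{g+j}$, and
$P=g+\sum p_j$ the sum of all shifts. The product has translation number
$(P+w)/r>0$. For this number to be a lower bound, one only needs
\begin{equation}
\label{eqn:convex}
y_{m+1,l-1}<y_{m,l},\qquad y_{N,l}=y_{0,l+w}.
\end{equation}
So the whole convex set of configurations satisfying \eqref{eqn:convex}
consists of minimal diagrams for~$\calC$.

If $w<N-1$, this set contains the configuration $y_{m,l}=(l+\xi_m)/r$ with
$\xi_0=0$ and $\xi_m=(m-1)w/(N-1)$ for $m\geq 1$. Here $Y_0=Y_1$. A small
perturbation puts two points of $Y_0$ into one step of~$Y_1$, which is
impossible in a minimal diagram. Thus $w=N-1$.

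If $P+w\geq 2$, the translation number remains positive when $S(X_1,1)$ is
lowered to $S(X_1,0)$, which again contradicts~\eqref{eqn:positive}. Thus
$P+w=1$, that is, $\sum(p_j+1)=2-2g$.

Finally, consider $s_{g+j}=S(Y,p_j)$. By minimality $Y$ is a single periodic
orbit, so $p_j$ is prime to~$r$. Write $r\beta_j=1+p_j\alpha_j'$ with
$1\leq\alpha_j'<r$. Raise the value on $(y_{-1},y_0]$ to the value on
$(y_0,y_1]$. The new map takes $r-1$ values. It sends $y_1$ to $y_0+\beta_j$ in
$\alpha_j'$ iterations, and it agrees at $y_0$ and~$y_1$. So its translation
number is $\beta_j/\alpha_j'$. By minimality this is not less than~$\theta_j$.
Hence $r$ is exceptional for~$\theta$.

The $p_j$ are determined by~$r$, and \eqref{eqn:convex} with $w=N-1$ is convex.
Moreover, $\theta$ and $-\theta$ cannot both have exceptional numbers. So
$\calC$ is determined by~$r$.
\end{proof}

\begin{prop}
\label{prop:reduce}
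Let $e\leq 0$. For each exceptional $r$ there is a collection of at most $r^g$
path components of $\calR(\theta)$, each containing a standard action of
level~$r$, with the following property. A prepared action in which $b_1$ has
$2k$ fixed points lies either in $\calP(\theta)$, or in one of these path
components for some $r\leq k$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:standard} we can deform the action to a standard one
with $k_1\leq k$. Suppose a path of frames leads to a fixed point of some $f_i$
with $k_i>1$. Prolong this path by Lemma~\ref{lem:tame}, lift it, and apply
Proposition~\ref{prop:standard} to lower $k_i$ to~$1$. After at most $g$ such
steps, either all levels equal~$1$ or Proposition~\ref{prop:stuck} applies. The
standard actions over the component $\calC$ of that proposition form at most
$r^g$ path components.
\end{proof}

\section{Invariants from the auxiliary orbifold}
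\label{section:separate}
We now show that exceptional levels cannot be lowered by any deformation. The
first step is an intrinsic definition of the level when $f>\id$.

\begin{lem}
\label{lem:level}
If $f>\id$, then $\tau(a)$ and $\tau(b)$ are rational. Suppose moreover that $b$
has a fixed point. Then $b-\id$ has no zero on the set of periodic points of
$a$, and it changes sign $2k\geq 2$ times along this set. Let $I_l$ be the
convex hulls of the maximal runs of periodic points on which $b>\id$. Any
periodic choice of points $x_l\in I_l$ is a marking of~$f$. For nearby pairs
the number $k$ is the same, and the new intervals lie in small neighbourhoods
of the old ones.
\end{lem}

We call $k$ the \emph{level of the pair}, and these markings its
\emph{natural markings}.

\begin{proof}
Rationality follows from $b'>b$ and $bab^{-1}=f^{-1}a<a$. It implies that
$\tau(a)$ is locally constant on the open set $\{f>\id\}\subset G^2$.

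Since $b'>b$, the map $a^{-1}$ sends $\{b\geq\id\}$ into $\{b>\id\}$, and $a$
sends $\{b\leq\id\}$ into $\{b<\id\}$. So both closed sets contain periodic
points of~$a$, and the sign of $b-\id$ is non-zero and constant along each
periodic orbit. Let $z$ be a periodic point between $I_l$ and~$I_{l+1}$. Then
$b'(z)<z$ and $b^{-1}(x_l)<\max I_l<z$, whence
$f(x_l)=b'b^{-1}(x_l)<z<x_{l+1}$.

The periodic points of a nearby map lie near those of~$a$, so $k$ cannot
increase. If a gap of $b$ contains a periodic point of~$a$, some $a^mT^l$ maps
the closure of that gap into the gap. It then maps a compact subinterval into
its own interior. So a periodic point persists there, and $k$ cannot decrease.
\end{proof}

\begin{lem}
\label{lem:order}
Let $h\geq 2$, let $r$ divide $2h-2$, and let $E_1,\ldots,E_h\in G$ satisfy
\begin{equation}
\label{eqn:cover}
E_h\cdots E_1\geq T^{(2h-2)/r}.
\end{equation}
Let $x_{i,l}$ be points with $x_{i,l+r}=x_{i,l}+1$ and
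$E_i(x_{i,l})\leq x_{i,l+1}$, ordered such that
\begin{equation}
\label{eqn:order}
x_{h,l}\leq\cdots\leq x_{1,l}\leq x_{h,l+1}.
\end{equation}
Then $E_i>\id$ for all~$i$. If all inequalities $E_i(x_{i,l})\leq x_{i,l+1}$ are
strict, then so are those in~\eqref{eqn:order}.
\end{lem}

\begin{proof}
With $x_{i+h,l}=x_{i,l-1}$, the hypotheses are invariant under cyclic
permutation of the~$E_i$. From $x_{i,l}\leq x_{i+1,l+1}$ we get inductively
\[ E_i\cdots E_1(x_{1,l})\leq x_{i,l+2i-1}\leq x_{1,l+2i-1}. \]
So $K=E_{h-1}\cdots E_1$ has $\tau(K)\leq(2h-3)/r$. If $E_h(Kx)\leq Kx$ for
some~$x$, then \eqref{eqn:cover} would give $\tau(K)\geq(2h-2)/r$. Hence
$E_h>\id$.

In the strict case, suppose $x_{1,l+1}=x_{2,l+1}$. This saves one index in the
induction, so $E_h\cdots E_1(x_{1,l})<x_{1,l+2h-2}$,
contradicting~\eqref{eqn:cover}.
\end{proof}

\begin{prop}
\label{prop:separate}
Let $r$ be exceptional for~$\theta$, and let $\rho_0\in\calR(\theta)$ be an
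$r$-fold lift. On the connected component of~$\rho_0$, the rotation numbers of
the $a_i$ and $b_i$ are rational, and hence constant. If that of $b_1$ is zero,
then $b_1$ has at least $2r$ fixed points for every action in this component.
\end{prop}

\begin{proof}
Let $\Sigma'$ and $\theta'$ be as in Section~\ref{section:roots}. For an action
in $\calR(\theta)$, put $q_j'=\psi_j^{-1}T^{\theta_j'}\psi_j\geq q_j$, where
$\psi_j$ is the average from Section~\ref{section:actions}. Then
\[ Z=f_1\cdots f_g\,q_1'\cdots q_n'\geq\id, \]
with strict inequality if $\theta\neq\theta'$. The maps $a_i,b_i,q_j'$ define a
circle action of the fundamental group of $\Sigma'$ minus a disc, whose
boundary is represented by~$Z$.

Since $\chi^{\orb}(\Sigma')\leq 0$, there is an orbifold covering $S\to\Sigma'$
of some degree $d$ by a closed surface of genus $h\geq 1$. Let $\gamma$ be one
of the simple closed curves $a_i,b_i$. A component of its preimage is
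non-separating in~$S$, because it projects to a non-zero rational homology
class. So we can choose standard generators $A_i,B_i$ for the handles of~$S$,
away from the $d$ lifted discs, with $B_1$ conjugate to a non-zero power
of~$\gamma$. Regard these as words in $a_i,b_i,q_j'$, and put $E_i=[A_i,B_i]$.
Then
\[ E_h\cdots E_1=T^m\cdot(\text{a product of $d$ conjugates of $Z$}). \]
This holds in the abstract group generated by $a_i,b_i,q_j'$ and a
central~$T$, subject to $(q_j')^{\alpha_j'}=T^{\beta_j}$. Apply the
homomorphism to $\Q$ with $T\mapsto 1$, $q_j'\mapsto\theta_j'$ and
$a_i,b_i\mapsto 0$. By~\eqref{eqn:rava} we obtain
$m=-d\sum\theta_j'=(2h-2)/r$. Thus \eqref{eqn:cover} holds on all
of~$\calR(\theta)$.

For $\rho_0$, all these maps commute with~$T^{1/r}$. Rescaling by $r$ gives
$\bar A_i,\bar B_i,\bar E_i\in G$ with $\bar E_h\cdots\bar E_1\geq T^{2h-2}$.

If $h=1$, then $\theta\neq\theta'$, so $E_1>\id$ on all of $\calR(\theta)$. The
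claims follow from Lemma~\ref{lem:level}, since the level of $(A_1,B_1)$ at
$\rho_0$, when $B_1$ has a fixed point, is $r$ times that of
$(\bar A_1,\bar B_1)$.

Now let $h\geq 2$. No commutator satisfies $\bar E_i\geq T$, as
$\bar E_i\bar B_i$ and $\bar B_i$ have the same translation number. Take any
points with $\bar E_i(x_i)<x_i+1$, and shift them by integers so that
$x_{i+1}\leq x_i<x_{i+1}+1$. Then
\[ x_1+2h-2\leq\bar E_h\cdots\bar E_1(x_1)<x_h+2h-1. \]
So the points $x_i+l$ satisfy \eqref{eqn:order}. By Lemma~\ref{lem:order},
applied with $r=1$, we have $\bar E_i>\id$, and the $x_i$ are distinct
modulo~$1$. This rules out a marking of $\bar E_i$ of level greater than~$1$,
for then $\bar E_i<T$, and $x_i$ could have been any point.

By Lemma~\ref{lem:euclid}, we can twist the words $(A_i,B_i)$ so that every
$B_i$ has a fixed point under~$\rho_0$. This does not change the~$E_i$, and we
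leave $B_1$ alone if it already has one. By what we have just seen, $\rho_0$
lies in the set $\calG\subset\calR(\theta)$ defined by these conditions: each
$E_i>\id$, each $B_i$ has a fixed point on the circle, each pair $(A_i,B_i)$ has
level~$r$, and some natural markings satisfy~\eqref{eqn:order}.

By Lemma~\ref{lem:order}, condition \eqref{eqn:order} is open as well as closed
on the connected set of natural markings. So at a point of $\calG$ it holds
strictly for all of them. With Lemma~\ref{lem:level}, this shows that $\calG$
is open.

For a convergent sequence in~$\calG$, pass to a subsequence along which the
markings converge. Lemma~\ref{lem:order} gives $E_i>\id$ in the limit. By
Lemma~\ref{lem:level} the limiting pairs have level~$r$, and the limiting
points are natural markings. So $\calG$ is closed, and it contains the
component of~$\rho_0$. Both claims now follow from Lemma~\ref{lem:level}.
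\end{proof}

\section{The components of the space of actions}
\label{section:components}
It remains to put the two bounds together. Recall that $g\geq 1$, that not all
$\theta_j$ are integers, and that the sign of $e$ can be changed by reflecting
the circle.

\begin{thm}
\label{thm:main}
Let $e=\sum\theta_j\leq 0$. If $\sum\lceil\theta_j\rceil<2-2g$, then
$\calR(\theta)$ is empty. Otherwise its connected components are
\begin{itemize}
\item the principal component $\calP(\theta)$, and
\item for each exceptional~$r$, the $r^{2g}$ components containing the $r$-fold
lifts of the actions in $\calP(r\theta)$. These are distinguished from each
other by the rotation numbers of $a_1,b_1,\ldots,a_g,b_g$, which take all
values in $(\frac1r\Z/\Z)^{2g}$.
\end{itemize}
All these components are distinct, so their number is $1+\sum_r r^{2g}$.
\end{thm}

\begin{proof}
If $\calR(\theta)$ is non-empty, Propositions \ref{prop:dense}
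and~\ref{prop:standard} produce a frame. Conversely, there are standard actions
over any frame. So the first statement follows from Lemma~\ref{lem:one}, where
the first inequality in \eqref{eqn:ehn} is automatic for $e\leq 0$.

Let $r$ be exceptional. Then $r\theta$ satisfies~\eqref{eqn:ehn}. It also
satisfies our standing assumption, since $r\theta_j\in\Z$ forces $\alpha_j'=1$
and $\theta_j=\beta_j$. Let $\calL_r$ be the set of $r$-fold lifts of actions
in $\calP(r\theta)$. It is invariant under twistings, and it is an
$r^{2g}$-fold covering space of $\calP(r\theta)$.

By Proposition~\ref{prop:separate}, the rotation numbers of the $a_i,b_i$ are
rational on~$\calL_r$, and hence on $\calP(r\theta)$. So they are constant on
$\calP(r\theta)$, and in fact zero, since we have seen a standard action in
which all $a_i,b_i$ have fixed points. Thus $\calL_r$ consists of $r^{2g}$
connected sheets, labelled by rotation numbers in $(\frac1r\Z/\Z)^{2g}$.
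Different sheets lie in different components of~$\calR(\theta)$, again by
Proposition~\ref{prop:separate}.

Consider the $r^g$ sheets on which all $b_i$ have rotation number zero. By
Lemma~\ref{lem:tame}, each contains a prepared action in which $b_1$ has $2r$
fixed points, namely a lift of a standard action of level~$1$. By
Proposition~\ref{prop:separate}, its component contains no standard action of
level less than~$r$. So it lies in one of the at most $r^g$ path components of
level $r$ in Proposition~\ref{prop:reduce}. By counting, each of those path
components meets~$\calL_r$.

The union of the components listed in the theorem therefore contains all
prepared actions. It is closed, being a finite union of components, and it is
invariant under twistings. By Proposition~\ref{prop:dense} it is all
of~$\calR(\theta)$. In particular, the components are open.

Finally, put $\calL_1=\calP(\theta)$, and suppose that a component meets both
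$\calL_r$ and $\calL_{r'}$ with $r'<r$. By Proposition~\ref{prop:dense} we may
assume, after a twisting, that it contains a prepared action. Then $b_1$ has
rotation number zero on the whole component. The sheet of $\calL_{r'}$ in it
contains an action in which $b_1$ has exactly $2r'$ fixed points. This
contradicts Proposition~\ref{prop:separate}.
\end{proof}

\begin{rems}
(1) For $g=n=1$ and $\theta_1=-1/\alpha$, the exceptional numbers are
$r=2,\ldots,\alpha-1$, and $\Sigma'$ is the torus for each of them. This gives
the example in the introduction. An $r$-fold lift of a Fuchsian action of
$\pi^{\orb}$ has $r|e|=|\chi^{\orb}(\Sigma)|$, so here only the components with
$r=\alpha-1$ contain geometric actions.

(2) The theorem concerns connected components. The proof shows that each of
them contains a dense path component. We do not know whether they are always
path-connected.

(3) In genus zero there is no handle in which to solve~\eqref{eqn:relation},
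and our argument gives no upper bound. The auxiliary orbifold still separates
components. Consider the Brieskorn sphere with multiplicities $(2,3,6m-1)$,
$m\geq 2$, and
\[ \theta=\Bigl(\frac12,\frac23,\frac{5m-1}{6m-1}-2\Bigr),\qquad
\theta'=\Bigl(\frac12,\frac23,\frac56-2\Bigr). \]
For $r=5,11,\ldots,6m-7$, the fractional parts of the $r\theta_j$ are positive
with sum less than~$1$, and the integer parts have sum~$-1$. The rotations
about the vertices of the corresponding hyperbolic triangle define an action in
$\calR(r\theta)$, whose $r$-fold lift lies in $\calR(\theta)$.

The orbifold $\Sigma'$ with cone orders $(2,3,6)$ is covered by a torus. As in
the proof of Proposition~\ref{prop:separate}, we get a pair $(A_1,B_1)$ with
$E_1>\id$, for every action in $\calR(\theta)$ and every choice of linearising
maps~$\psi_j$. The latter choices form a convex set. So over each component,
after a fixed twisting, the pair has constant level. At the $r$-fold lift we
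can choose the $\psi_j$ such that the pair lies in the $r$-fold cover
of~$\PSL$, and then its level is~$r$. Hence $\calR(\theta)$ has at least $m-1$
components. For smooth foliations, compare \cite{bowd16,voge16}.
\end{rems}

\end{document}
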